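# Infinitely many positive solutions of Yamabe-type equations with potentials in $L^{n/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g)$ be a closed manifold of dimension $n\ge4$, and let $-\Delta+V$ be coercive. Chen and Ma recently completed the proof that $-\Delta u+Vu=u^{(n+2)/(n-2)}$ has a positive solution when $V$ is smooth. We prove that it has infinitely many, with distinct energies, as soon as $V$ exceeds the Yamabe potential by a positive constant on some ball. We assume only $V\in L^{n/2}$, and this exponent is optimal. We deduce existence for every coercive $V\in L^{n/2}$ that is lower semicontinuous almost everywhere. We also remove the smallness hypothesis from the Benci–Cerami theorem on $\mathbb R^n$, $n\ge4$.

## 1. Introduction

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold with scalar curvature $R_g$. Put $q=\frac{2n}{n-2}$ and $c_n=\frac{n-2}{4(n-1)}$. For $V\in L^{n/2}(M)$ consider
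$$-\Delta u+Vu=u^{q-1}.\tag{1.1}$$
A *positive solution* is a weak solution $u\in H^1(M)$ with $u>0$ a.e. Set
$$h=V-c_nR_g,\qquad Q(u)=\int_M|\nabla u|^2+Vu^2,\qquad J(u)=\frac12Q(u)-\frac1q\int_Mu_+^q .$$
We call $V$ *coercive* if the first eigenvalue $\lambda_1$ of $-\Delta+V$ is positive. Let $S$ be the best constant in the Euclidean inequality $S\|w\|_q^2\le\|\nabla w\|_2^2$. The mass and the energy of one bubble are
$$m=S^{n/2},\qquad e=m/n.$$

### Known results

For $h\equiv0$, (1.1) is the Yamabe equation, which is solvable in the coercive case [14]. Bahri and Brezis [2, 3] obtained a positive solution for every coercive $V\in L^\infty$ when $3\le n\le5$, and under homological assumptions on $M$ when $n\ge6$. They conjectured that these assumptions are unnecessary. Chen and Ma [6] proved this for $V\in C^\infty$. Their theorem gives one solution, and it is the best general result I know of.

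For a fixed potential with $h>0$ somewhere, infinitely many positive solutions have been constructed under symmetry assumptions. See Chen–Wei–Yan [7] for $n\ge5$, Vétois–Wang [16] for $n=4$, and Peng–Wang–Yan [15]. These results cover constant potentials above the Yamabe value on the round sphere.

On $\mathbb R^n$, Benci and Cerami [4] found one positive solution of $-\Delta u+au=u^{q-1}$ for a class of potentials $a\ge0$ subject to the bound $\|a\|_{n/2}<(2^{2/n}-1)S$.

### New results

**Theorem A.** *Let $n\ge4$ and let $V\in L^{n/2}(M)$ be coercive. Assume that*
$$h\ge h_0\ \text{ a.e. in some nonempty open set, for some constant }h_0>0.\tag{P}$$
*Then (1.1) has infinitely many positive solutions $u_j$, with energies*
$$J(u_j)=k_je+\theta_j,\qquad k_j\in\{0,1,2,\dots\},\qquad e>\theta_1>\theta_2>\dots>0,\quad\theta_j\to0 .$$
*If $V\in L^s$ for some $s>n/2$, then $\|u_j\|_\infty\to\infty$.*

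In particular, for continuous coercive $V$, the set of positive solutions is noncompact in $C^0$ as soon as $V>c_nR_g$ at a single point. No symmetry or nondegeneracy is needed.

**Theorem B.** *Let $n\ge4$ and $V\in L^{n/2}(M)$. Suppose that $h=0$ a.e., or that $\operatorname{ess\,inf}_Oh\ne0$ for some nonempty open set $O$. Then (1.1) has a positive solution if and only if $V$ is coercive. The hypothesis holds:*

1. *whenever $V$ is lower semicontinuous at almost every point;*
2. *for $V+\lambda$, where $V\in L^{n/2}$ is arbitrary, for all $\lambda\in\mathbb R$ with at most one exception.*

Theorem B contains the theorem of [6] for $n\ge4$. The case $n=3$ of that theorem is due to Bahri and Brezis.

**Corollary C.** *Let $n\ge4$ and $0\le a\in L^{n/2}(\mathbb R^n)$, with $a$ bounded below by a positive constant on some ball. Then $-\Delta u+au=u^{q-1}$ has infinitely many positive solutions in $D^{1,2}(\mathbb R^n)$, with distinct energies.*

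**Remarks.**

1. The exponent $n/2$ is optimal. Section 7 gives a coercive potential that satisfies (P), is smooth off one point, lies in weak $L^{n/2}$, and admits no positive solution.
2. Condition (P) cannot be dropped from Theorem A. For smooth $V$ with $h<0$ everywhere, the set of positive solutions is compact (Druet [10]).
3. If $V$ is smooth, $h>0$ everywhere and $n\neq6$, sets of solutions with bounded energy are precompact (Druet [9]). In that case Theorem A also gives $J(u_j)\to\infty$.
4. I do not prove the Bahri–Brezis conjecture for all bounded measurable potentials. The case left open is that $h\not\equiv0$ has essential infimum $0$ on every nonempty open set.

### Method

Theorem A follows from the next statement.

**Proposition 1.1.** *Under the hypotheses of Theorem A, for every $\eta>0$ and every sufficiently large power of two $K$, the functional $J$ has a Palais–Smale sequence at a level in $(Ke,Ke+\eta]$.*

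The topological idea is that of Chen and Ma. Configurations of $K$ points in a common fibre of a map $f:M\to\mathbb R^{n-1}$ have odd intersection number with a family of binary-tree configurations. This is a form of Gromov's Borsuk–Ulam theorem [12]. The use of exact local mass constraints and of a pointwise envelope bound also comes from [6]. Three ingredients are new.

- A random construction gives a map $f$ such that $|V|$ has little mass near *every* fibre (Section 3). This yields an upper bound for $L^{n/2}$ potentials that is independent of $K$ (Section 4).
- A lower bound is proved by harmonic replacement. It needs no regularity of $V$ and holds for all $n\ge4$ (Section 5).
- A direct linking argument replaces the argument by contradiction in [6]. It works in the presence of other solutions (Section 6).

## 2. Preliminaries

Multiplication by $V\in L^{n/2}$ is compact from $H^1$ to $H^{-1}$. Hence $\lambda_1$ has a nonnegative eigenfunction, and for coercive $V$ the norm $Q^{1/2}$ is equivalent to the $H^1$ norm. Until Section 7 we assume that $n\ge4$ and that $V$ is coercive.

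Let $d$ be the distance of $g$, and let $B(a,r)$ denote geodesic balls. Fix $r_*\in(0,1)$ below the injectivity radius. Fix a smooth function $\rho$ on $M\times M$ that is positive off the diagonal and equals $d^2$ where $d\le r_*$. For $a\in M$ and $0<\delta\le r_*/2$ define
$$\phi_{a,\delta}=[n(n-2)]^{\frac{n-2}4}\Big(\frac{\delta}{\delta^2+\rho(a,\cdot)}\Big)^{\frac{n-2}2}.$$
In normal coordinates near $a$, this is a dilate of $U(z)=[n(n-2)]^{(n-2)/4}(1+|z|^2)^{-(n-2)/2}$. This function satisfies $-\Delta U=U^{q-1}$ and $\int_{\mathbb R^n}U^q=m$.

We use three published results.

**(F1) Struwe's decomposition** ([11, Theorem 3.1], with the classification in [5]). Let $J_1$ be the functional $J$ for $V\equiv1$. Let $w_j\ge0$ be a Palais–Smale sequence for $J_1$ at level $c$, with $w_j\rightharpoonup0$. Then $c=ke$ for an integer $k\ge0$. Along a subsequence, $w_j=\sum_{i=1}^k\phi_{a_{i,j},\delta_{i,j}}+o(1)$ in $L^q$, with $\delta_{i,j}\to0$. (The cut-off bubbles of [11] differ from ours by $o(1)$ in $L^q$.)

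**(F2) A local Sobolev inequality** (Druet [8]). If $R_g(x_0)<0$, then domains contained in a sufficiently small ball $O$ about $x_0$ satisfy the Euclidean isoperimetric inequality. By Schwarz symmetrization, $S\|w\|_q^2\le\|\nabla w\|_2^2$ for all $w\in H^1_0(O)$.

**(F3) The minimax principle** [17, Theorem 2.8]. Let $X_0$ be a closed subset of a metric space $X$, and let $G:X\to H^1$ be continuous. Let $c=\inf_H\sup_XJ\circ H$, where $H:X\to H^1$ ranges over the continuous maps equal to $G$ on $X_0$. If $\sup_{X_0}J\circ G<c<\infty$, then $J$ has a Palais–Smale sequence at level $c$.

**Lemma 2.1.** *If $J$ has a Palais–Smale sequence at a level $c\notin e\mathbb Z$, then (1.1) has a positive solution $u$ with $J(u)=c-ke$ for some integer $k\ge0$.*

*Proof.* The sequence $(u_j)$ is bounded, because $J(u_j)-\frac1qJ'(u_j)u_j=\frac1nQ(u_j)$. Pass to a weak and a.e. limit $u$. Then $J'(u)=0$, and testing with $u_-$ gives $u\ge0$.

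Put $w_j=u_j-u$. Then $(V-1)w_j\to0$ in $H^{-1}$. The Brezis–Lieb argument gives
$$(u_j)_+^q-u^q-(w_j)_+^q\to0\ \text{ in }L^1,\qquad (u_j)_+^{q-1}-u^{q-1}-(w_j)_+^{q-1}\to0\ \text{ in }L^{q/(q-1)}.$$
So $(w_j)$ is a Palais–Smale sequence for $J_1$ at level $c-J(u)$. Testing with $(w_j)_-$ shows that $(w_j)_-\to0$ in $H^1$. By (F1) applied to $(w_j)_+$, we get $c-J(u)=ke$. In particular $u\not\equiv0$.

Testing (1.1) with $(u+\epsilon)^{-1}$ gives $\int|\nabla\log(1+u/\epsilon)|^2\le\|V\|_1$. If $u$ vanished on a set of positive measure, Poincaré's inequality would bound $\log(1+u/\epsilon)$ in $L^2$ as $\epsilon\to0$. This would force $u\equiv0$. Hence $u>0$ a.e. ∎

## 3. A map with thin fibres

For $\Gamma\subset M$ write $N_r(\Gamma)=\{d(\cdot,\Gamma)<r\}$.

**Proposition 3.1.** *Let $0\le W\in L^{n/2}(M)$. There is a continuous map $f:M\to\mathbb R^{n-1}$ such that*
$$\omega(r):=\sup_{b\in\mathbb R^{n-1}}\ r^{2-n}\int_{N_r(f^{-1}(b))}W\ \longrightarrow\ 0\qquad(r\to0).$$

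The moment estimate in the proof is modelled on Kaufman's uniform dimension theorem for Brownian motion [13].

*Proof.* For $j\ge0$ let $r_j=2^{-j}\operatorname{diam}M$, and let $\mathcal N_j$ be a maximal subset of $M$ with mutual distances at least $r_j$. The balls $B(a,r_j)$, $a\in\mathcal N_j$, cover $M$. The balls $B(a,r_j/2)$ are disjoint, and the balls $B(a,2r_j)$ have bounded overlap. Put
$$w(j,a)=r_j^{2-n}\int_{B(a,r_j)}W .$$
By Hölder's inequality these numbers are bounded. After scaling $W$ we may assume $w\le1$. For $k\ge0$ let
$$\mathcal N_{j,k}=\{a\in\mathcal N_j:2^{-k-1}<w(j,a)\le2^{-k}\},\qquad \nu_k=\sum_{j\ge0}\#\mathcal N_{j,k}.$$

*Step 1: counting over all scales.* Let $\mathcal MW$ be the Hardy–Littlewood maximal function. If $a\in\mathcal N_{j,k}$, then $r_j^{-2}\le C2^k\mathcal MW$ on $B(a,r_j/2)$. For fixed $j$ these balls are disjoint, and each has volume at least $cr_j^n$. Summing a geometric series and using the maximal theorem, we get
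$$\nu_k\le C\int_M\ \sum_{j:\ r_j^{-2}\le C2^k\mathcal MW(x)}r_j^{-n}\ dV_g(x)\le C2^{kn/2}\int_M(\mathcal MW)^{n/2}\le C2^{kn/2}.\tag{3.1}$$

*Step 2: the random map.* Let $\alpha=(n-\frac32)/(n-1)\in(0,1)$ and $\zeta_{j,a}=(2-d(a,\cdot)/r_j)_+$. Let $\xi_{j,a}$ be independent random vectors, uniformly distributed in $[0,1]^{n-1}$. Define
$$f=\sum_{j\ge0}r_j^\alpha\sum_{a\in\mathcal N_j}\xi_{j,a}\,\zeta_{j,a}.$$
For every value of the $\xi_{j,a}$,
$$|f(x)-f(x')|\le C\sum_jr_j^\alpha\min\{1,d(x,x')/r_j\}\le C_0\,d(x,x')^\alpha .$$
Call a subset of $\mathcal N_j$ *level* if its image under $f$ has diameter at most $4C_0r_j^\alpha$.

Fix $p=4n$ and distinct points $a_1,\dots,a_p\in\mathcal N_j$. For $i\ge2$ let $d_i=\min_{l<i}d(a_i,a_l)$. Choose $j'$ with $d_i/6<r_{j'}\le d_i/3$, and choose $a'\in\mathcal N_{j'}$ with $d(a',a_i)<r_{j'}$. Then $\zeta_{j',a'}(a_i)\ge1$, while $\zeta_{j',a'}(a_l)=0$ for $l<i$.

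Condition on all the variables other than $\xi_{j',a'}$. This fixes $f(a_1),\dots,f(a_{i-1})$, and $f(a_i)$ is then uniformly distributed in a cube of side at least $r_{j'}^\alpha$. Doing this for $i=p,p-1,\dots,2$ gives
$$\mathbb P\big(\{a_1,\dots,a_p\}\text{ is level}\big)\le C\prod_{i=2}^p(r_j/d_i)^{n-3/2}.\tag{3.2}$$

*Step 3: level sets are small.* For $a\in\mathcal N_j$, the $l$-th nearest other point of $\mathcal N_j$ is at distance at least $cr_jl^{1/n}$, by comparison of volumes. Therefore
$$\sum_{a'\in\mathcal N_{j,k}\setminus\{a\}}\Big(\frac{r_j}{d(a,a')}\Big)^{n-3/2}\le C\sum_{1\le l\le\nu_k}l^{-1+\frac3{2n}}\le C\nu_k^{\frac3{2n}}.$$
Let $L_k$ be the number of ordered $p$-tuples of distinct points that form a level subset of $\mathcal N_{j,k}$, summed over $j$. Sum (3.2) over $a_p,\dots,a_2$ in this order, and then over $(j,a_1)$. This gives
$$\mathbb EL_k\le C\nu_k^{1+\frac{3(p-1)}{2n}} .$$
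Let $Y_{j,k}$ be the largest cardinality of a level subset of $\mathcal N_{j,k}$, and let $Y_k=\max_jY_{j,k}$. Then $(Y_k-p)_+^p\le L_k$. By Jensen's inequality and (3.1),
$$\mathbb EY_k\le p+C\nu_k^{\frac1p+\frac3{2n}}=p+C\nu_k^{\frac7{4n}}\le C2^{7k/8}.$$
Hence $\sum_k2^{-k}Y_k<\infty$ almost surely. Fix an $f$ with this property.

*Step 4: conclusion.* Let $\Gamma=f^{-1}(b)$. The set $N_{r_j}(\Gamma)$ is covered by the balls $B(a,r_j)$ with $a\in\mathcal N_j$ and $d(a,\Gamma)<2r_j$. Their centres satisfy $|f(a)-b|\le2C_0r_j^\alpha$, so they form a level set. Thus
$$\omega(r_j)\le\sum_k2^{-k}Y_{j,k}.$$
For fixed $k$ we have $Y_{j,k}=0$ for large $j$, because $\nu_k<\infty$. Dominated convergence gives $\omega(r_j)\to0$. Finally, $\omega(r)\le2^{n-2}\omega(r_j)$ for $r_{j+1}<r\le r_j$. ∎

## 4. An upper bound independent of the number of bubbles

Put $W=1+|V|$ and $T=2^{n/2}$. For $x\in M^K$ and $t\in[0,T]^K$ define
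$$G_\delta(x,t)=\max_i\,t_i\phi_{x_i,\delta},\qquad\Phi_{x,\delta}=\max_i\phi_{x_i,\delta}.$$
The map $(x,t,\delta)\mapsto G_\delta(x,t)$ is continuous into $H^1$. It is invariant under permutations of the pairs $(x_i,t_i)$.

**Lemma 4.1.** *There are constants $A,\gamma>0$, independent of $K,x,t,\delta$, such that the following holds with $E_\delta(x)=A\int_MW\Phi_{x,\delta}^2$.*

*(a) $J(G_\delta(x,t))\le Ke+E_\delta(x)$.*

*(b) If some $t_i\in\{0,T\}$, or if $d(x_i,x_l)\le\delta$ for some $i\ne l$, then $J(G_\delta(x,t))\le Ke-\gamma+E_\delta(x)$.*

*Proof.* First consider one bubble $\phi=\phi_{a,\delta}$, and let $r=d(a,\cdot)$. For $r\le r_*$ we have $\Delta r=(n-1)/r+O(r)$ and $r|\partial_r\phi|\le(n-2)\phi$. For $r\ge r_*$ we have $|\Delta\phi|\le C\phi$. Hence
$$-\Delta\phi\le\phi^{q-1}+C\phi\quad\text{on }M.\tag{4.1}$$
Let $\Theta=1+O(r^2)$ be the volume density in normal coordinates at $a$. Put $\beta=\phi^q/\Theta$ on $B(a,r_*)$, and $\beta=0$ elsewhere. Since $r^2\phi^{q-2}\le C$, we have
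$$\int_M\beta\le m,\qquad\phi^q\le\beta+Cr^2\phi^q\le\beta+C\phi^2.\tag{4.2}$$

Now write $G=G_\delta(x,t)$ and $\Phi=\Phi_{x,\delta}$, and let $\phi_i,\beta_i$ correspond to $x_i$. By (4.1), $-\Delta(t_i\phi_i)\le(\Phi^{q-2}+C)G$ for each $i$. By Kato's inequality the maximum satisfies the same bound, so $-\Delta G\le(\Phi^{q-2}+C)G$ weakly. Test with $G$ and use $G\le T\Phi$. This gives
$$J(G)\le\int_M\Phi^q\,\kappa(G/\Phi)+C\int_MW\Phi^2,\qquad\kappa(s)=\frac{s^2}2-\frac{s^q}q .\tag{4.3}$$
The function $\kappa$ has maximum $\kappa(1)=1/n$ and is strictly decreasing on $[1,\infty)$. By (4.2),
$$\int_M\Phi^q\le\int_M\max_i\beta_i+C\int_M\Phi^2\le Km+C\int_M\Phi^2.\tag{4.4}$$
This proves (a). For (b) there are three cases.

- If $t_i=0$, apply (a) to the other $K-1$ points.
- If $t_i=T$, then on $B(x_i,\delta)$ we have $\phi_i\ge2^{-(n-2)/2}\sup\Phi$, so $G\ge2\Phi$ there. Since $\int_{B(x_i,\delta)}\Phi^q\ge c$, the bound obtained from (4.3) improves by $c(\kappa(1)-\kappa(2))$.
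- If $d(x_i,x_l)\le\delta$, then $\min(\beta_i,\beta_l)\ge c\delta^{-n}$ on $B(x_i,\delta)$. Since $\max_k\beta_k\le\sum_k\beta_k-\min(\beta_i,\beta_l)$, the bound (4.4) improves by a positive constant. ∎

**Lemma 4.2.** *Let $f$ be given by Proposition 3.1 for $W=1+|V|$. There is a function $\varepsilon(\delta)$, independent of $K$ and tending to $0$ as $\delta\to0$, such that*
$$E_\delta(x)\le\varepsilon(\delta)\quad\text{whenever }f(x_1)=\dots=f(x_K).$$
*Moreover, $E_\delta(x)\le K\varepsilon(\delta)$ for every $x\in M^K$.*

*Proof.* Suppose that all the $x_i$ lie in one fibre $\Gamma$. Then $\Phi_{x,\delta}^2\le C\delta^{n-2}(\delta+d(\cdot,\Gamma))^{4-2n}$. A dyadic decomposition in $d(\cdot,\Gamma)$ gives
$$E_\delta(x)\le C\sum_{l\ge0}2^{-l(n-2)}\omega(2^l\delta)=:\varepsilon(\delta).$$
The function $\omega$ tends to $0$ at $0$ and satisfies $\omega(r)\le r^{2-n}\|W\|_1$, so it is bounded. Hence $\varepsilon(\delta)\to0$ by dominated convergence. The last assertion follows from the case $K=1$ and $\Phi_{x,\delta}^2\le\sum_i\phi_{x_i,\delta}^2$. ∎

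## 5. A lower bound

In Sections 5 and 6 we assume (P).

**A conformal normalization.** Let $\varphi>0$ be smooth. The substitution
$$\tilde g=\varphi^{q-2}g,\qquad\tilde u=u/\varphi,\qquad\tilde V=c_nR_{\tilde g}+\varphi^{2-q}h$$
preserves $Q$, $J$ and Palais–Smale sequences. Take $x_0$ in the open set of (P). Choose $\varphi$ with $\varphi(x_0)=1$ and $\Delta\varphi(x_0)=c_nR_g(x_0)+h_0/2$. Then $c_nR_{\tilde g}(x_0)=-h_0/2$, and $\tilde V\ge h_0/4$ a.e. near $x_0$.

By (F2), in proving Proposition 1.1 we may therefore assume that there is a ball $O$ with
$$V\ge h_0/4\ \text{ a.e. in }O,\qquad S\|w\|_q^2\le\|\nabla w\|_2^2\ \text{ for }w\in H^1_0(O).\tag{5.1}$$
We apply Sections 3 and 4 to this normalized metric and potential.

Identify $O$, by a chart, with a ball about the origin of $\mathbb R^n$. Write $D(a,r)$ for coordinate balls. Integrals and norms are still those of $g$.

Fix $K$ and a compact set $\mathcal Y\subset O^K$ of configurations of distinct points. Choose $r>0$ so that, for every $y\in\mathcal Y$, the closed balls $\overline{D(y_i,4r)}$ are disjoint and contained in $O$. Take a smooth function $\vartheta:\mathbb R^n\to[0,\pi/2]$ that equals $0$ on $D(0,r)$ and $\pi/2$ outside $D(0,2r)$. Put
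$$\chi=\cos\vartheta,\qquad\chi_i=\chi(\cdot-y_i)\quad(1\le i\le K),\qquad\chi_0=\Big(1-\sum_{i\ge1}\chi_i^2\Big)^{1/2}.$$
The functions $\chi_0,\dots,\chi_K$ are smooth on $M$, and $0\le1-\sum_{i\ge1}\chi_i\le\chi_0$. For $u\in H^1(M)$ and $y\in\mathcal Y$ define
$$\Psi(u,y)=\Big(\int_M(\chi_iu_+)^q-m,\ \int_M(z-y_i)(\chi_iu_+)^q\,dV_g(z)\Big)_{i=1}^K\in(\mathbb R^{n+1})^K,$$
$$P(u,y)=\|u\|_2+\|\chi_0u\|_q .$$
Both are continuous. The equation $\Psi=0$ prescribes the local masses and centres of mass. Smallness of $P$ expresses concentration.

**Proposition 5.1.** *There is $\tau>0$ such that $\Psi(u,y)=0$ and $P(u,y)\le\tau$ imply*
$$J(u)\ge Ke+\tau P(u,y)^2 .$$

*Proof.* Otherwise there is a sequence of pairs $(u,y)$, whose index we suppress, with
$$\Psi=0,\qquad0<P\to0,\qquad J(u)\le Ke+o(P^2).\tag{5.2}$$
We pass to subsequences freely. Constants may depend on $K$, $\mathcal Y$ and $r$. Put
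$$w_i=\chi_iu_+,\qquad\Lambda=Q(u)-Km,\qquad b=\int_Mu_+^q-Km,\qquad M'=M\setminus\bigcup_iD(y_i,r).$$
Then $\int w_i^q=m$, the norms $\|u_+\|_q$ are bounded, and
$$J(u)-Ke=\Lambda/2-b/q.\tag{5.3}$$
We will show that $b=o(P^2)$ and $\Lambda\ge cP^2$, which contradicts (5.2).

*Step 1: concentration.* Bernoulli's inequality gives $0\le1-\sum_{i\ge1}\chi_i^q\le\frac q2\chi_0^2$. By Hölder's inequality,
$$0\le b\le\frac q2\|\chi_0u\|_q^2\,\|u_+\|_{L^q(M')}^{q-2}.\tag{5.4}$$
We also have the localization identity
$$Q(u)=\sum_{i\ge0}Q(\chi_iu)-\int_M\sum_{i\ge0}|\nabla\chi_i|^2u^2 .$$
Together with coercivity and $V\ge0$ on $O$, it gives
$$\Lambda\ge\sum_{i\ge1}\big(\|\nabla w_i\|_2^2-m\big)+c\|\chi_0u\|_q^2-C\|u\|_2^2.\tag{5.5}$$
Each term of the sum is nonnegative, by (5.1) and $Sm^{2/q}=m$. By (5.2)–(5.4), $\Lambda\le o(1)$. Hence $\|\nabla w_i\|_2^2\to m$.

Thus $w_i$ is a bounded minimizing sequence for the nonnegative functional $\|\nabla w\|_2^2-S\|w\|_q^2$ on $H^1_0(O)$. The derivative of this functional is uniformly continuous on a neighbourhood of fixed size of the sequence, so it tends to zero along the sequence. Since $S\|w_i\|_q^{2-q}=1$, this means that
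$$-\Delta w_i-w_i^{q-1}\to0\quad\text{in }H^{-1}(O).$$
The supports stay in a compact subset of $O$, so the convergence also holds in $H^{-1}(M)$. Since $w_i\to0$ in $L^2$, we can apply (F1) at level $e$. It gives $w_i=\phi_{a_i,\delta_i}+o(1)$ in $L^q$, with $\delta_i\to0$. The centre of mass condition gives $a_i-y_i\to0$. Since $\|\chi_0u\|_q\to0$, we conclude that
$$u_+=\sum_{i=1}^K\phi_{a_i,\delta_i}+o(1)\quad\text{in }L^q.\tag{5.6}$$
In particular $\|u_+\|_{L^q(M')}\to0$, and (5.4) yields $b=o(P^2)$.

*Step 2: we claim that*
$$\int_Mu_+^{q-1}=o(\|u\|_2).\tag{5.7}$$
Let $\bar\delta=\max_i\delta_i$. Rescaling (5.6) about a bubble of scale $\bar\delta$ gives
$$\liminf\ \bar\delta^{-2}\|u\|_2^2\ge\int_{\mathbb R^n}U^2 .$$
The right side is positive, and it is infinite when $n=4$. So $\bar\delta^{(n-2)/2}=o(\|u\|_2)$ for every $n\ge4$.

For fixed $R$ let $\Omega=\bigcup_iB(a_i,R\delta_i)$. Since $n\ge4$, we have $2(q-2)\le q$. Hölder's inequality on $\Omega$ and on its complement gives
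$$\int_Mu_+^{q-1}\le C(R\bar\delta)^{\frac{n-2}2}+C\|u\|_2\,\|u_+\|_{L^q(M\setminus\Omega)}^{q-2}.$$
By (5.6), the upper limit of $\|u_+\|_{L^q(M\setminus\Omega)}$ tends to $0$ as $R\to\infty$. This proves (5.7).

*Step 3: harmonic replacement.* Write $u=u_0+\sum_{i\ge1}u_i$, where $u_i\in H^1_0(D(y_i,4r))$ and $u_0$ is $Q$-orthogonal to all these spaces. Then $Q(u)=\sum_{i\ge0}Q(u_i)$.

In $D(y_i,4r)$ we have $\Delta u_0=Vu_0$ with $V\ge0$. By Kato's inequality $|u_0|$ is subharmonic there, and so
$$\sup_{D(y_i,2r)}|u_0|\le C\|u_0\|_2\le CQ(u_0)^{1/2}.$$
Put $\mu=Q(u_0)^{1/2}\int_Mu_+^{q-1}$. The mass constraint gives
$$m=\int_M\chi_i^qu_+^{q-1}(u_i+u_0)\le m^{\frac{q-1}q}\|u_i\|_q+C\mu .$$
Hence $\|u_i\|_q\ge m^{1/q}-C\mu$, and therefore
$$S\|u_i\|_q^2\ge S\big(2m^{1/q}\|u_i\|_q-m^{2/q}\big)\ge m-C\mu .$$
By (5.1), coercivity and Young's inequality,
$$\Lambda\ge Q(u_0)+\frac{h_0}4\sum_{i\ge1}\|u_i\|_2^2-C\mu\ge c\|u\|_2^2-C\Big(\int_Mu_+^{q-1}\Big)^2 .$$
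By (5.7), eventually $\Lambda\ge\frac c2\|u\|_2^2$. Then (5.5) gives $\|\chi_0u\|_q^2\le C\Lambda$. Thus $\Lambda\ge c'P^2$, as required. ∎

## 6. Linking: proof of Proposition 1.1

We may assume $\eta\le\gamma/2$. Let $f$ and $\varepsilon(\delta)$ be as in Lemma 4.2. Fix $\delta_1\le r_*/2$ such that $\varepsilon(\delta)<\eta$ for all $\delta\le\delta_1$. Let $K=2^\ell$ be so large that among any $K$ points of $M$ there are two at distance at most $\delta_1$.

Let $\mathcal C\subset M^K$ be the open set of configurations of distinct points. Let $\mathbb V\subset(\mathbb R^{n-1})^K$ be the subspace of arrays with sum zero. Its dimension is $N=(n-1)(K-1)$. For a map $F$ with values in $\mathbb R^{n-1}$ put
$$s_F(x)=\Big(F(x_i)-\frac1K\sum_lF(x_l)\Big)_{i=1}^K\in\mathbb V .$$
This vanishes exactly when the $x_i$ lie in one fibre of $F$.

### 6.1. Tree configurations

We recall the construction of [12] and [6, Proposition 4.2]. Label the leaves of the complete binary tree of depth $\ell$ by $1,\dots,K$. For an internal vertex $I$, of depth $|I|$, define $\mathsf h_I\in\mathbb R^K$ as follows. It equals $1$ on the leaves below the left child of $I$, $-1$ on the leaves below the right child, and $0$ on the other leaves. These $K-1$ Haar vectors form a basis of the vectors with sum zero.

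Let $\mathcal T=(\mathbb S^{n-1})^{K-1}$, with one factor for each internal vertex. Then $\dim\mathcal T=N$. For $v\in\mathcal T$ put
$$y_i(v)=\epsilon\sum_I4^{-|I|}\,\mathsf h_I(i)\,v_I ,$$
where $\epsilon>0$ is so small that these points always lie in $O$. If the leaves $i,l$ separate at $I$, then $|y_i-y_l|\ge\frac43\epsilon\,4^{-|I|}$. So $y$ maps $\mathcal T$ into $\mathcal C$.

The automorphism group $\Sigma\subset\mathfrak S_K$ of the tree has order $2^{K-1}$. It permutes the $\mathsf h_I$ up to sign and preserves depth. Let it act on the $v_I$ by the same signed permutations, so that $y$ is equivariant. This action is free. Indeed, a nontrivial automorphism fixes a vertex $I$ whose children it exchanges, and it then sends $v_I$ to $-v_I$.

**Lemma 6.1.** *If $F:O\to\mathbb R^{n-1}$ is smooth and $0$ is a regular value of $s_F\circ y$, then the zeros of $s_F\circ y$ form an odd number of $\Sigma$-orbits.*

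*Proof.* The map $s_F\circ y$ is a transverse section of the rank $N$ bundle $\mathcal T\times_\Sigma\mathbb V$ over the closed $N$-manifold $\mathcal T/\Sigma$. So the parity of its number of zeros is independent of $F$.

Take for $F$ the projection $\pi$ to the first $n-1$ coordinates. Then $s_\pi(y(v))$ is the image of $(\pi v_I)_I$ under a linear isomorphism. It vanishes exactly when each $v_I$ is one of the two poles. These $2^{K-1}$ zeros are nondegenerate, and they form one orbit because the action is free. ∎

Apply Proposition 5.1 to $\mathcal Y=y(\mathcal T)$. This fixes $r,\Psi,P$ and $\tau$. Put $\sigma=\tau^3$.

### 6.2. The initial scale

Define the compact set
$$\mathcal R=\{(x,t,v):\ v\in\mathcal T,\ |x_i-y_i(v)|\le r/2,\ |t_i-1|\le1/2\ \text{ for all }i\},$$
and on it the map
$$\Psi^0(x,t,v)=\big(m(t_i^q-1),\ mt_i^q(x_i-y_i(v))\big)_{i=1}^K .$$
For $(x,t,v)\in M^K\times[0,T]^K\times\mathcal T$ write $\Psi^\delta(x,t,v)=\Psi(G_\delta(x,t),y(v))$.

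**Lemma 6.2.** *For all sufficiently small $\delta>0$:*

*(i) every zero of $\Psi^\delta$ lies in the interior of $\mathcal R$, after a permutation of the pairs $(x_i,t_i)$;*

*(ii) $P(G_\delta(x,t),y(v))<\tau$ on $\mathcal R$;*

*(iii) $|\Psi^\delta-\Psi^0|<|\Psi^0|$ on $\partial\mathcal R$.*

*Proof.* If $D(y_i,3r)$ contains none of the $x_l$, then $\int(\chi_iG_\delta)^q=O(\delta^n)$. So for small $\delta$, at a zero of $\Psi^\delta$, each of these $K$ disjoint balls contains exactly one $x_l$. After a permutation, $|x_i-y_i|\le3r$ for all $i$.

On the compact set defined by these inequalities, the $x_i$ are uniformly separated. As $\delta\to0$, the measure $G_\delta^q\,dV_g$ concentrates with mass $mt_i^q$ at $x_i$. Hence $\Psi^\delta$ converges uniformly on this set to
$$\big(m(t_i^q\chi(x_i-y_i)^q-1),\ mt_i^q\chi(x_i-y_i)^q(x_i-y_i)\big)_{i=1}^K .$$
This limit equals $\Psi^0$ on $\mathcal R$. It vanishes only when $x=y(v)$ and all $t_i=1$. This gives (i) and (iii). On $\mathcal R$, both $\|G_\delta\|_2$ and $\|\chi_0G_\delta\|_q$ tend to zero uniformly, which gives (ii). ∎

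Fix $\delta_0\in(0,\delta_1)$ such that Lemma 6.2 holds for $\delta_0$ and $K\varepsilon(\delta_0)\le\sigma/2$.

### 6.3. The minimax class

By Lemma 4.2, $s_f$ has no zero in the compact set
$$\{x\in M^K:\ E_\delta(x)\ge\eta\text{ for some }\delta\in[\delta_0,\delta_1]\}.$$
The same is then true of $s_F$ for every $F$ that is uniformly close enough to $f$.

Choose such an $F$ that is smooth, and for which $0$ is a regular value of both $s_F|_{\mathcal C}$ and $s_F\circ y$. To see that this is possible, first approximate $f$ by a smooth map. Then embed $M$ in a Euclidean space and add a small polynomial map of degree at most $K$. Such polynomials take arbitrary values at any $K$ distinct points. By parametric transversality, almost every choice works.

The set $Z=\{x\in\mathcal C:s_F(x)=0\}$ is a submanifold of dimension $nK-N$, closed in $\mathcal C$. The group $\mathfrak S_K$ acts freely on it, and
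$$E_\delta(x)<\eta\qquad\text{for }x\in Z,\ \delta\in[\delta_0,\delta_1].\tag{6.1}$$
Put
$$\mathcal B=\big(Z\times(0,T)^K\big)/\mathfrak S_K,\qquad X=\mathcal B\times[\delta_0,\delta_1].$$
The test functions $G_\delta(x,t)$ define a continuous map $G:X\to H^1$. Let
$$X_-=\{J\circ G\le Ke-\gamma/2\},\qquad X_0=X_-\cup(\mathcal B\times\{\delta_0\}).$$
By Lemma 4.1(a), Lemma 4.2 and (6.1),
$$\sup_XJ\circ G\le Ke+\eta,\qquad\sup_{X_0}J\circ G\le Ke+\sigma/2.\tag{6.2}$$

By Lemma 4.1(b), (6.1) and the choice of $K$, we have $\mathcal B\times\{\delta_1\}\subset X_-$.

Moreover, $X\setminus X_-$ is relatively compact in $X$. To see this, consider the closed subset of $Z\times[0,T]^K\times[\delta_0,\delta_1]$ on which $J(G_\delta(x,t))\ge Ke-\gamma/2$. By Lemma 4.1(b) and (6.1), the points $x_i$ are $\delta_0$-separated on this subset, so it is compact. For the same reason, $0<t_i<T$ on it.

**Lemma 6.3.** *Every continuous $H:X\to H^1$ with $H=G$ on $X_0$ satisfies $\sup_XJ\circ H\ge Ke+\sigma$.*

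*Proof.* Suppose that $J\circ H<Ke+\sigma$ on $X$. The map
$$(\xi,v)\longmapsto\Psi(H(\xi),y(v)),\qquad(\xi,v)\in X\times\mathcal T,$$
is $\Sigma$-equivariant in $v$. It therefore defines a homotopy, with parameter $\delta\in[\delta_0,\delta_1]$, of sections of the vector bundle
$$\mathcal B\times\big(\mathcal T\times_\Sigma(\mathbb R^{n+1})^K\big)\longrightarrow\mathcal B\times(\mathcal T/\Sigma).$$
The rank is $(n+1)K$. The base is a manifold without boundary of the same dimension, since $(nK-N)+K+N=(n+1)K$.

Let $\mathcal Z$ be the set of zeros of this homotopy at which $P(H(\xi),y(v))\le\tau$. It is closed. By Proposition 5.1,
$$J(H(\xi))\ge Ke+\tau P^2\quad\text{on }\mathcal Z.$$
This has two consequences. First, $P<\tau$ on $\mathcal Z$, so $\mathcal Z$ is open in the full zero set. Second, $\xi\notin X_-$ on $\mathcal Z$, so $\mathcal Z$ is compact and does not meet $\{\delta=\delta_1\}$. By homotopy invariance of the mod 2 intersection number with the zero section, the part of $\mathcal Z$ at $\delta=\delta_0$ has intersection number $0$.

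We now compute this number directly. At $\delta=\delta_0$ we have $H=G$, so the section is given by $\Psi^{\delta_0}$. Let $\Sigma$ act diagonally on $\mathcal R$. The natural map
$$\big(\mathcal R\cap\{x\in Z\}\big)/\Sigma\longrightarrow\mathcal B\times(\mathcal T/\Sigma)$$
is injective, because on $\mathcal R$ the ordering of the $x_i$ is determined by $v$. On the part coming from the interior of $\mathcal R$, it is a diffeomorphism onto a relatively compact open set $\mathcal U$.

By Lemma 6.2(i) and (ii), all zeros of the section lie in $\mathcal U$, and they all belong to $\mathcal Z$. By Lemma 6.2(iii), the linear homotopy from $\Psi^{\delta_0}$ to $\Psi^0$, which is equivariant, has no zero on $\partial\mathcal U$. So we may count the zeros of $\Psi^0$ in $\mathcal U$ instead.

These zeros are given by $t_i=1$ and $x=y(v)\in Z$. They correspond bijectively to the $\Sigma$-orbits of zeros of $s_F\circ y$. They are nondegenerate. Indeed, a vector in the kernel of the differential satisfies $\dot t=0$ and $dy(\dot v)=\dot x\in\ker ds_F$. Since $d(s_F\circ y)$ is invertible at such a point, $\dot v=0$ and $\dot x=0$.

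By Lemma 6.1 the number of these zeros is odd. This is a contradiction. ∎

By Lemma 6.3 and (6.2), the minimax value $c$ of (F3) satisfies
$$\sup_{X_0}J\circ G<Ke+\sigma\le c\le Ke+\eta .$$
Hence $J$ has a Palais–Smale sequence at level $c$. This proves Proposition 1.1. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Apply Proposition 1.1 repeatedly with smaller and smaller $\eta$. This gives Palais–Smale levels $K_je+\theta_j$ with $e>\theta_1>\theta_2>\dots>0$ and $\theta_j\to0$. By Lemma 2.1 there are positive solutions with $J(u_j)=k_je+\theta_j$ and $k_j\in\mathbb Z$. Since $J(u_j)=\frac1nQ(u_j)>0$, we have $k_j\ge0$. These energies are pairwise distinct.

Now let $V\in L^s$ with $s>n/2$, and suppose that a subsequence of $(u_j)$ is bounded in $L^\infty$. By elliptic estimates, a further subsequence converges uniformly, and then in $W^{2,s}$, to a solution $u\ge0$. The identity $Q(u_j)=\|u_j\|_q^q$ bounds $\|u_j\|_q$ from below, so $u\not\equiv0$. Harnack's inequality gives $\min u>0$.

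Since $W^{2,s}\subset C^0$, both $J$ and the map $w\mapsto-\Delta w+Vw-w^{q-1}\in L^s$ are real analytic near $u$ in $W^{2,s}$. The derivative of this map at $u$ is Fredholm. By Lyapunov–Schmidt reduction, the solutions near $u$ lie in a finite-dimensional analytic submanifold, and they are critical points of the restriction of $J$ to it. By the Łojasiewicz gradient inequality, those sufficiently near $u$ all have energy $J(u)$. This contradicts the distinctness of the energies $J(u_j)$. ∎

**Proof of Theorem B.** Let $u$ be a positive solution, and let $\varphi_1\ge0$ be a first eigenfunction. Then $\lambda_1\int u\varphi_1=\int u^{q-1}\varphi_1>0$, so $V$ is coercive.

Conversely, let $V$ be coercive. If $h=0$ a.e., the solution of the Yamabe problem [14] gives a positive solution. If $\operatorname{ess\,inf}_Oh>0$, Theorem A applies.

If $\operatorname{ess\,inf}_Oh<0$, choose a Lebesgue point $a$ of $h$ with $h(a)<0$, and put $\phi=\phi_{a,\delta}$. Aubin's expansion [1] for $n\ge4$ gives, as $\delta\to0$,
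$$\int_M|\nabla\phi|^2+c_nR_g\phi^2=S\|\phi\|_q^2+o(\|\phi\|_2^2).$$
Here $\|\phi\|_2^2$ has order $\delta^2$ for $n\ge5$, and order $\delta^2|\log\delta|$ for $n=4$. The region away from $a$ contributes only $O(\delta^{n-2})$.

The probability densities $\phi^2/\|\phi\|_2^2$ are radially decreasing near $a$, and they tend to zero uniformly outside each neighbourhood of $a$. By the layer-cake formula and the Lebesgue property, $\int h\phi^2=(h(a)+o(1))\|\phi\|_2^2$. Hence $Q(\phi)<S\|\phi\|_q^2$ for small $\delta$, and
$$\max_{t>0}J(t\phi)=\frac1n\Big(\frac{Q(\phi)}{\|\phi\|_q^2}\Big)^{n/2}<e .$$
The mountain pass theorem gives a Palais–Smale sequence at a level in $(0,e)$, and Lemma 2.1 gives a positive solution.

It remains to check assertions 1 and 2. Suppose that $V$ is lower semicontinuous a.e. The hypothesis of the theorem is clear unless $h\ge0$ a.e. and $h>0$ on a set of positive measure. In that case the set contains a point of lower semicontinuity, and (P) holds near that point. For assertion 2, note that $\operatorname{ess\,inf}_M(h+\lambda)$ vanishes for at most one $\lambda$. ∎

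**Proof of Corollary C.** Stereographic projection identifies $D^{1,2}(\mathbb R^n)$ with $H^1(\mathbb S^n)$. It transforms the equation into (1.1) on the round sphere, with
$$h=\tfrac14(1+|z|^2)^2a(z),\qquad\|h\|_{L^{n/2}(\mathbb S^n)}=\|a\|_{L^{n/2}(\mathbb R^n)},$$
and it preserves the energy. The potential $V=c_nR_g+h$ is coercive and satisfies (P). Theorem A applies. ∎

**Optimality of the exponent.** Take $a(z)=\epsilon(1+|z|^2)^{-1}$ with any $\epsilon>0$. On the sphere this corresponds to $h=\epsilon(1+|z|^2)/4\ge\epsilon/4$. This function is smooth off the pole and is comparable to $\epsilon\,d(\cdot,\text{pole})^{-2}$. So $V$ lies in weak $L^{n/2}$, and in $L^s$ for every $s<n/2$. By Hardy's inequality, $Q^{1/2}$ is still equivalent to the $H^1$ norm.

A positive solution would give a smooth positive solution $u\in D^{1,2}(\mathbb R^n)$ of $-\Delta u+au=u^{q-1}$. Since $|\nabla u|^2+au^2+u^q$ is integrable, the boundary terms in Pohozaev's identity tend to zero along a sequence of large spheres. Combining that identity with $\int|\nabla u|^2+au^2=\int u^q$ gives
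$$0=\int_{\mathbb R^n}(2a+z\cdot\nabla a)\,u^2=2\epsilon\int_{\mathbb R^n}\frac{u^2}{(1+|z|^2)^2},$$
which is impossible. Thus Theorems A and B fail if $L^{n/2}$ is replaced by weak $L^{n/2}$, or by $L^s$ with $s<n/2$.
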